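\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\SV}{SV}
\DeclareMathOperator{\id}{id}

\title{The spectrum of simplicial volume via cyclic shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Heuer and L\"oh proved that the simplicial volumes of closed $d$-manifolds are dense in~$\R_{\geq 0}$ for every~$d\geq 4$, and that they include all non-negative rationals for~$d=4$. We give a short proof of both results by showing that, in dimensions at least~$4$, simplicial volumes can be multiplied by arbitrary non-negative rationals. The proof rests on one observation: in the mapping torus of the cyclic shift on a suitable power of a manifold, the diagonal class keeps its $l^1$-semi-norm but becomes divisible by a prescribed integer.
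\end{abstract}

\section{Introduction}

Gromov's simplicial volume~$\|M\|$ measures how efficiently the fundamental class of an oriented closed connected (occ) manifold~$M$ can be written as a real combination of singular simplices~\cite{Gromov}. Let $\SV(d)\subset\R_{\geq 0}$ denote the set of its values on occ $d$-manifolds. For $d=2$ and $d=3$, the classification of surfaces and geometrisation imply that $0$ is isolated in~$\SV(d)$; see \cite[Section~2.2]{HL}. Heuer and L\"oh discovered that this fails in all higher dimensions. Their main results \cite[Theorems~A and~B]{HL} are the following.

\begin{theorem}[no gap; Section~\ref{subsec:A}]\label{thm:A}
If $d\geq 4$, then $\SV(d)$ is dense in~$\R_{\geq 0}$. In particular, for each~$\epsilon>0$, some occ $d$-manifold has simplicial volume in~$(0,\epsilon]$.
\end{theorem}

\begin{theorem}[rational values; Section~\ref{subsec:B}]\label{thm:B}
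We have $\Q_{\geq 0}\subset\SV(4)$.
\end{theorem}

Their proof starts from stable commutator length, which they compute on the universal central extension of Thompson's circle group. Filling norms and glueing along amenable subgroups turn these values into $l^1$-semi-norms of $2$-classes. Cross-products, for which Theorem~\ref{thm:B} requires a new exact norm formula, and Thom realisation then produce the manifolds. The later constructions of transcendental~\cite{HLtrans} and of algebraic irrational~\cite{FFL} simplicial volumes also go through stable commutator length.

In this article, we prove Theorems~\ref{thm:A} and~\ref{thm:B} without any of these steps. We deduce them from the following statement, which appears to be new.

\begin{theorem}[rational scaling; Section~\ref{subsec:C}]\label{thm:C}
Let $d\geq 4$, let $M$ be a smooth occ $d$-manifold, and let $q\in\Q_{\geq 0}$. Then there is a smooth occ $d$-manifold~$W$ with
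\[ \|W\| = q\cdot\|M\|. \]
\end{theorem}

For Theorem~\ref{thm:A} we take $M$ to be hyperbolic, and for Theorem~\ref{thm:B} we take $M$ to be a product of two surfaces.

\subsection*{Method}

The problem is to divide a fundamental class by an integer without losing integrality. To do this, we embed $M$ diagonally into~$M^N$ and pass to the mapping torus of the cyclic shift of the factors. The diagonal is fixed by the shift, and so its semi-norm remains~$\|M\|$. On the other hand, the diagonal class is a sum of pieces, each of which involves at most $d$ of the $N$ factors. The shift permutes these pieces in long orbits, and in the mapping torus all pieces in an orbit become equal. This makes the diagonal class divisible.

\begin{theorem}[division; Section~\ref{subsec:D}]\label{thm:D}
Let $d,n\geq 1$ be integers, let $M$ be a smooth occ $d$-manifold, and let $T$ be the mapping torus of the cyclic shift on~$M^N$, where $N=n\cdot d!$. Then there is a class~$\beta\in H_d(T;\R)$ with
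\[ \|\beta\|_1=\frac1n\cdot\|M\| \]
that is an integral linear combination of classes~$f_*[M]$ of continuous maps $f\colon M\to T$.
\end{theorem}

The class~$\beta$ comes with a representation by manifolds. Connected sums, surgery on circles and Gromov's mapping theorem therefore suffice to obtain Theorem~\ref{thm:C}.

The ingredients have the following origins. The pieces of the diagonal are the \emph{modified diagonals} of algebraic geometry, introduced by Gross and Schoen~\cite{GrossSchoen}; their vanishing in homology when there are many factors is known in that setting~\cite{OGrady}. Sorting K\"unneth components into orbits of a cyclic shift is familiar from the construction of Steenrod's reduced powers~\cite[Chapter~VII]{Steenrod} and from the homology of wreath products. The semi-norm of the diagonal is computed by the usual transfer argument. The concluding combination of surgery with the mapping theorem is the one used by Crowley and L\"oh~\cite[Theorem~3.1]{CL} and by Heuer and L\"oh~\cite[Theorem~8.1]{HL}. We prove all of these steps below.

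\subsection*{Organisation of this article}

Section~\ref{sec:sv} fixes notation and states the three results on simplicial volume that we quote. Section~\ref{sec:shift} treats the cyclic shift and contains the proof of Theorem~\ref{thm:D}. In Section~\ref{sec:mfd} we pass to manifolds, prove Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}, and comment on related problems.

\section{Simplicial volume}\label{sec:sv}

\subsection{The $l^1$-semi-norm}

From now on, singular chains and homology have real coefficients. For a chain~$c\in C_d(X)$, let $|c|_1$ be the sum of the absolute values of its coefficients. The \emph{$l^1$-semi-norm} of~$\alpha\in H_d(X)$ is
\[ \|\alpha\|_1:=\inf\bigl\{|c|_1 \bigm| \text{$c$ is a cycle representing~$\alpha$}\bigr\}, \]
and the \emph{simplicial volume} of an occ manifold~$M$ with fundamental class~$[M]$ is $\|M\|:=\|[M]\|_1$. A chain map that does not increase~$|\cdot|_1$ induces a map on homology that does not increase~$\|\cdot\|_1$. In particular, $\|f_*\alpha\|_1\leq\|\alpha\|_1$ for every continuous map~$f$.

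\begin{thm}[mapping theorem {\cite[Section~3.1]{Gromov}}; see also \cite{Ivanov}, {\cite[Corollary~5.11, Lemma~6.1]{Frigerio}}]\label{thm:mapping}
Let $f\colon Y\to X$ be a continuous map of connected countable CW-complexes that induces an isomorphism on fundamental groups. Then $\|f_*\alpha\|_1=\|\alpha\|_1$ for all~$d$ and all~$\alpha\in H_d(Y)$.
\end{thm}

\subsection{Two known values}

Each of Theorems~\ref{thm:A} and~\ref{thm:B} needs one manifold to start from. The following two facts, like the mapping theorem, are also inputs of the original proof.

\begin{exmp}[hyperbolic manifolds]\label{exa:hyp}
For every $d\geq 2$ there is an occ hyperbolic $d$-manifold~\cite{Borel}, and every such manifold has positive simplicial volume~\cite{Gromov}\cite[Chapter~6]{Thurston}.
\end{exmp}

\begin{exmp}[a product of surfaces]\label{exa:bucher}
Let $\Sigma_2$ be the occ surface of genus~$2$. Bucher proved that $\|\Sigma_2\times\Sigma_2\|=24$ \cite[Corollary~3]{Bucher}.
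\end{exmp}

\section{The mapping torus of the cyclic shift}\label{sec:shift}

We compute the semi-norm of the diagonal class (Section~\ref{subsec:norm}), split this class into pieces (Section~\ref{subsec:pieces}), and count their orbits (Section~\ref{subsec:D}).

\begin{setup}\label{setup}
Let $M$ be a smooth occ manifold of dimension~$d\geq 1$ and let $N\geq 1$. We index the factors of $P:=M^N$ by~$\Z/N$ and define the \emph{cyclic shift} $s\colon P\to P$ by $s(x)_j:=x_{j-1}$. Its \emph{mapping torus} is
\[ T:=(P\times\R)/\Z, \qquad\text{where } k\cdot(x,t):=\bigl(s^k(x),t+k\bigr). \]
This is a closed connected smooth manifold; we do not need it to be orientable. Let $i\colon P\to T$, $x\mapsto[x,0]$, be the inclusion of a fibre. The maps $x\mapsto[s(x),t]$ with $t\in[0,1]$ form a homotopy from $i\circ s$ to~$i$, and so
\begin{equation}\label{eq:shift}
  i_*\circ s_*=i_* \colon H_d(P)\to H_d(T).
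\end{equation}
Finally, let $\Delta\colon M\to P$, $y\mapsto(y,\dots,y)$, be the diagonal and let
\[ \alpha:=i_*\Delta_*[M]\in H_d(T). \]
\end{setup}

\subsection{The $l^1$-semi-norm of the diagonal}\label{subsec:norm}

\begin{lemma}\label{lem:norm}
In Setup~\ref{setup}, we have $\|\alpha\|_1=\|M\|$.
\end{lemma}

\begin{proof}
As $\alpha$ is the image of~$[M]$ under a continuous map, $\|\alpha\|_1\leq\|M\|$.

For the other inequality, note that $s^N=\id$, so that the subgroup $N\Z$ acts on $P\times\R$ only through the second factor. Hence
\[ P\times(\R/N\Z)\to T,\qquad (x,t+N\Z)\mapsto[x,t] \]
is an $N$-sheeted covering. Let $p\colon P\times(\R/N\Z)\to M$ be the projection to the factor of~$P$ with index~$0$. For a singular simplex~$\sigma$ in~$T$ with lifts $\sigma_1,\dots,\sigma_N$, we set
\[ \tau(\sigma):=\frac1N\cdot\sum_{k=1}^N p\circ\sigma_k. \]
The lifts of~$\sigma$ restrict bijectively to the lifts of each face of~$\sigma$. Thus $\tau$ defines a chain map $C_*(T)\to C_*(M)$, and it does not increase~$|\cdot|_1$.

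Let $\rho$ be a singular simplex in~$M$. Since $s\circ\Delta=\Delta$, the lifts of $i\circ\Delta\circ\rho$ are the $N$ simplices $(\Delta\circ\rho,\,k+N\Z)$ with $k\in\{1,\dots,N\}$. The map~$p$ sends each of them to~$\rho$, so $\tau(i\circ\Delta\circ\rho)=\rho$. Therefore $\tau_*\alpha=[M]$, which gives $\|M\|\leq\|\alpha\|_1$.
\end{proof}

\subsection{Modified diagonals}\label{subsec:pieces}

Fix a constant map $e\colon M\to M$. For $J\subset\Z/N$, let $\Delta_J\colon M\to P$ be the map whose $j$-th coordinate is $\id_M$ if $j\in J$ and is $e$ otherwise. For $I\subset\Z/N$, we define the \emph{modified diagonal}
\begin{equation}\label{eq:gamma}
  \gamma_I:=\sum_{J\subset I}(-1)^{|I\setminus J|}\cdot(\Delta_J)_*[M]\in H_d(P).
\end{equation}

\begin{lemma}\label{lem:pieces}
These classes have the following properties.
\begin{enumerate}
\item We have $\Delta_*[M]=\sum_{I\subset\Z/N}\gamma_I$.
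\item If $I=\emptyset$ or $|I|>d$, then $\gamma_I=0$.
\item For all~$I$, we have $s_*\gamma_I=\gamma_{I+1}$, where $I+1:=\{j+1\mid j\in I\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The K\"unneth theorem identifies $H_*(P)$ with $H_*(M)^{\otimes N}$ in such a way that a product of maps $f_j\colon M\to M$ induces $\bigotimes_j(f_j)_*$. For $I\subset\Z/N$, consider the endomorphism
\[ \Pi_I:=\bigotimes_{j\in\Z/N}\varphi_j,
   \qquad\text{where }
   \varphi_j:=\begin{cases}\id-e_* & \text{if $j\in I$},\\ e_* & \text{if $j\notin I$}.\end{cases} \]
Multiplying out the factors $\id-e_*$ and comparing with~\eqref{eq:gamma}, we find that
\[ \gamma_I=\Pi_I\bigl(\Delta_*[M]\bigr). \]

\emph{Ad~1.} We have $\sum_I\Pi_I=\bigl((\id-e_*)+e_*\bigr)^{\otimes N}=\id$.

\emph{Ad~2.} Since $M$ is connected, $e_*$ is the identity in degree~$0$ and is zero in positive degrees. Hence the image of~$\Pi_\emptyset$ lies in degree~$0$. Moreover, the image of $\id-e_*$ lies in positive degrees, and so the image of~$\Pi_I$ lies in degrees at least~$|I|$. As $\gamma_I$ has degree~$d\geq 1$, the claim follows.

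\emph{Ad~3.} This follows from~\eqref{eq:gamma}, because $s\circ\Delta_J=\Delta_{J+1}$.
\end{proof}

\subsection{Counting orbits: Proof of Theorem~\ref{thm:D}}\label{subsec:D}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
We use Setup~\ref{setup} with $N=n\cdot d!$. The group~$\Z/N$ acts by translation on the set of all $I\subset\Z/N$ with $1\leq|I|\leq d$. Let $\mathcal R$ be a set of orbit representatives. Each such~$I$ is a non-empty union of cosets of its stabiliser~$S_I$. Thus $|S_I|\leq d$, and so $|S_I|$ divides~$d!$. By~\eqref{eq:gamma}, the class
\[ \beta:=\sum_{I\in\mathcal R}\frac{d!}{|S_I|}\cdot i_*\gamma_I\in H_d(T) \]
is therefore an integral linear combination of the classes $(i\circ\Delta_J)_*[M]$.

The orbit of~$I$ has $N/|S_I|$ elements, and $i_*\gamma_I$ is constant along this orbit by~\eqref{eq:shift} and the third part of Lemma~\ref{lem:pieces}. The first two parts of that lemma now give
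\[ \alpha=\sum_{1\leq|I|\leq d}i_*\gamma_I
         =\sum_{I\in\mathcal R}\frac{N}{|S_I|}\cdot i_*\gamma_I
         =n\cdot\beta. \]
By Lemma~\ref{lem:norm}, we conclude that $n\cdot\|\beta\|_1=\|\alpha\|_1=\|M\|$.
\end{proof}

\section{Manifolds with prescribed simplicial volumes}\label{sec:mfd}

It remains to turn the classes of Theorem~\ref{thm:D} into fundamental classes. This is the only step that requires~$d\geq 4$.

\subsection{Surgery: Proof of Theorem~\ref{thm:C}}\label{subsec:C}

The following argument is standard; compare \cite[proof of Theorem~3.1]{CL}.

\begin{prop}\label{prop:surgery}
Let $d\geq 4$ and let $X$ be a finite connected CW-complex. Let $\beta\in H_d(X)$ be an integral linear combination of classes~$(f_j)_*[M_j]$, where the $M_j$ are smooth occ $d$-manifolds and the $f_j\colon M_j\to X$ are continuous. Then there is a smooth occ $d$-manifold~$W$ with $\|W\|=\|\beta\|_1$.
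\end{prop}

\begin{proof}
By Theorem~\ref{thm:mapping}, it suffices to find $W$ together with a map $W\to X$ that is an isomorphism on~$\pi_1$ and sends $[W]$ to~$\beta$.

\emph{Surjectivity on~$\pi_1$.} Repeating manifolds and reversing orientations, we may write $\beta=\sum_{j=1}^k(f_j)_*[M_j]$. After a homotopy, all the~$f_j$ preserve base points. For each loop~$g$ in a finite generating set of~$\pi_1(X)$, we add the map
\[ S^1\times S^{d-1}\xrightarrow{\ \mathrm{pr}\ }S^1\xrightarrow{\ g\ }X \]
to the list of the~$f_j$. This does not change the sum, because $H_d(S^1)=0$. Let $V$ be the oriented connected sum of all the~$M_j$, and let $h\colon V\to X$ be the pinch map $V\to\bigvee_jM_j$ followed by~$\bigvee_jf_j$. Then $h_*[V]=\beta$. The pinch map is an isomorphism on~$\pi_1$ by van Kampen's theorem, and so $\pi_1(h)$ is surjective.

\emph{Injectivity on~$\pi_1$.} As $\pi_1(V)$ is finitely generated and $\pi_1(X)$ is finitely presented, the kernel~$K$ of~$\pi_1(h)$ is the normal closure of finitely many elements. By general position, their conjugacy classes are represented by disjoint smoothly embedded circles in~$V$. These circles have trivial normal bundles, since $V$ is orientable. We attach a $2$-handle $D^2\times D^{d-1}$ to $V\times[0,1]$ along each of the circles in~$V\times\{1\}$. The result is a compact connected oriented smooth bordism~$Y$ from $V=V\times\{0\}$ to a closed oriented smooth $d$-manifold~$W$.

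Up to homotopy, $Y$ is obtained from~$V$ by attaching $2$-cells along the circles, so $\pi_1(Y)=\pi_1(V)/K$. Since $h$ is null-homotopic on each circle, it extends to a map $F\colon Y\to X$, and $\pi_1(F)$ is an isomorphism. Read from the other end, $Y$ is obtained from $W\times[0,1]$ by attaching handles of index $d-1\geq 3$. Hence $W$ is connected and the inclusion $W\to Y$ is an isomorphism on~$\pi_1$. Finally, $[W]$ and $[V]$ have the same image in~$H_d(Y)$. Thus $F|_W$ is an isomorphism on~$\pi_1$ and sends $[W]$ to~$h_*[V]=\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Write $q=m/n$ with integers $m\geq 0$ and $n\geq 1$, and let $\beta\in H_d(T)$ be the class given by Theorem~\ref{thm:D}. The closed connected smooth manifold~$T$ is a finite connected CW-complex. Proposition~\ref{prop:surgery}, applied to~$m\cdot\beta$, yields a smooth occ $d$-manifold~$W$ with
\[ \|W\|=m\cdot\|\beta\|_1=q\cdot\|M\|. \qedhere \]
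\end{proof}

\subsection{Density: Proof of Theorem~\ref{thm:A}}\label{subsec:A}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $M$ be an occ hyperbolic $d$-manifold, so that $\|M\|>0$ (Example~\ref{exa:hyp}). By Theorem~\ref{thm:C}, the set $\SV(d)$ contains $\Q_{\geq 0}\cdot\|M\|$, which is dense in~$\R_{\geq 0}$.
\end{proof}

\subsection{Dimension~$4$: Proof of Theorem~\ref{thm:B}}\label{subsec:B}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $q\in\Q_{\geq 0}$. We apply Theorem~\ref{thm:C} to $\Sigma_2\times\Sigma_2$ with the factor~$q/24$. By Example~\ref{exa:bucher}, the resulting $4$-manifold has simplicial volume~$q$.
\end{proof}

\subsection{Related problems}

The proofs above are complete without Thom's realisation theorem. If one does invoke it, then the smoothness assumption on~$M$ in Theorem~\ref{thm:C} can be dropped.

\begin{rmk}[topological manifolds]
Let $M$ be an occ topological manifold of dimension~$d\geq 4$. It has the homotopy type of a finite complex~\cite{KS}, so for some integer $k\geq 1$ the class $k\cdot[M]$ is the image of the fundamental class of a closed oriented smooth manifold \cite[Th\'eor\`eme~III.4]{Thom}. By Proposition~\ref{prop:surgery}, the number $k\cdot\|M\|$ is the simplicial volume of a smooth occ $d$-manifold, to which we may apply Theorem~\ref{thm:C} with the factor~$q/k$. Consequently, for $d\geq 4$, the whole set~$\SV(d)$ is closed under multiplication by~$\Q_{\geq 0}$, and each of its elements is attained by a smooth manifold.
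\end{rmk}

In particular, to extend Theorem~\ref{thm:B} to a dimension~$d\geq 5$, it is enough to find one positive rational number in~$\SV(d)$. We do not pursue this here. Our method only rescales known values, and so it does not recover the formula relating simplicial volume to stable commutator length \cite[Theorem~F]{HL}.

The manifolds constructed for Theorem~\ref{thm:C} have fundamental group $\pi_1(M)^N\rtimes\Z$, where $N$ grows with the denominator of~$q$, and nothing in the construction makes them aspherical. Thus the argument does not address the gap problem for a fixed fundamental group~\cite{Loeh} or for aspherical manifolds~\cite[Section~8.4]{HL}.

{\small
\begin{thebibliography}{Thu80}

\bibitem[Bor63]{Borel}
A.~Borel. Compact Clifford--Klein forms of symmetric spaces. \emph{Topology} 2 (1963), 111--122.

\bibitem[BK08]{Bucher}
M.~Bucher-Karlsson. The simplicial volume of closed manifolds covered by $\mathbb H^2\times\mathbb H^2$. \emph{J. Topol.} 1 (2008), 584--602.

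\bibitem[CL15]{CL}
D.~Crowley, C.~L\"oh. Functorial seminorms on singular homology and (in)flexible manifolds. \emph{Algebr. Geom. Topol.} 15 (2015), 1453--1499.

\bibitem[FL23]{FFL}
F.~Fournier-Facio, Y.~Lodha. Second bounded cohomology of groups acting on $1$-manifolds and applications to spectrum problems. \emph{Adv. Math.} 428 (2023), 109162.

\bibitem[Fri17]{Frigerio}
R.~Frigerio. \emph{Bounded cohomology of discrete groups}. Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

\bibitem[Gro82]{Gromov}
M.~Gromov. Volume and bounded cohomology. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 56 (1982), 5--99.

\bibitem[GS95]{GrossSchoen}
B.~H.~Gross, C.~Schoen. The modified diagonal cycle on the triple product of a pointed curve. \emph{Ann. Inst. Fourier} 45 (1995), 649--679.

\bibitem[HL21]{HL}
N.~Heuer, C.~L\"oh. The spectrum of simplicial volume. \emph{Invent. Math.} 223 (2021), 103--148. arXiv:1904.04539.

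\bibitem[HL24]{HLtrans}
N.~Heuer, C.~L\"oh. Transcendental simplicial volumes. \emph{Ann. Inst. Fourier} 74 (2024), no.~2. arXiv:1911.06386.

\bibitem[Iva87]{Ivanov}
N.~V.~Ivanov. Foundations of the theory of bounded cohomology. \emph{J. Soviet Math.} 37 (1987), 1090--1115.

\bibitem[KS69]{KS}
R.~C.~Kirby, L.~C.~Siebenmann. On the triangulation of manifolds and the Hauptvermutung. \emph{Bull. Amer. Math. Soc.} 75 (1969), 742--749.

\bibitem[L\"oh23]{Loeh}
C.~L\"oh. The spectrum of simplicial volume with fixed fundamental group. \emph{Geom. Dedicata} 217 (2023), article~16. arXiv:2205.14877.

\bibitem[O'G14]{OGrady}
K.~G.~O'Grady. Computations with modified diagonals. \emph{Rend. Lincei Mat. Appl.} 25 (2014), 249--274. arXiv:1311.0757.

\bibitem[SE62]{Steenrod}
N.~E.~Steenrod, D.~B.~A.~Epstein. \emph{Cohomology operations}. Ann. of Math. Stud. 50, Princeton Univ. Press, 1962.

\bibitem[Tho54]{Thom}
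R.~Thom. Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables. \emph{Comment. Math. Helv.} 28 (1954), 17--86.

\bibitem[Thu80]{Thurston}
W.~P.~Thurston. \emph{The geometry and topology of three-manifolds}. Lecture notes, Princeton, 1980.

\end{thebibliography}}

\end{document}
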